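# On Igusa's theorem and non-abelian level structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Igusa and Ekedahl, the monodromy of ordinary curves in characteristic $p$ on their abelian $p$-covers is as large as possible. We show that this fails for non-abelian $p$-covers, for every $p$ and every genus $g\geq2$, because the monodromy satisfies a functional equation. Up to finite index, this equation is the only constraint in the stable range of the Johnson filtration, and in every degree on the metabelian quotient. We deduce exact counts of components of Hurwitz stacks of étale $p$-group covers.

**Contents.** 1. Introduction · 2. The pro-$p$ monodromy of ordinary curves · 3. Degenerations and lifts of ordinary curves · 4. A functional equation by Fox calculus · 5. The non-abelian Igusa problem

## 1. Introduction

Let $p$ be a prime and $g\geq2$, and let $\mathcal M$ be the moduli stack over $\overline{\mathbb F}_p$ of ordinary smooth proper curves of genus $g$ with one marked point. For a geometric point $(X,x)$ of $\mathcal M$, the maximal pro-$p$ quotient $F=\pi_1^p(X,x)$ of the étale fundamental group is free pro-$p$ of rank $g$, by a theorem of Shafarevich. The universal curve gives the *universal pro-$p$ monodromy representation*
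$$\rho\colon \pi_1(\mathcal M)\longrightarrow \operatorname{Aut}F,$$
whose image we denote by $\mathsf M$. For a finite $p$-group $G$, the orbits of $\mathsf M$ on the set of surjections $F\to G$ are the irreducible components of the Hurwitz stack $\mathcal H_g(G)$ of connected étale $G$-covers of genus $g$ curves over $\overline{\mathbb F}_p$.

The action of $\mathsf M$ on $F^{ab}$ is the whole of $\mathrm{GL}_g(\mathbb Z_p)$. This is due to Igusa in genus one [Igu68] and to Ekedahl in general [Eke91]. It leaves the following question.

> **The non-abelian Igusa problem.** *How large is $\mathsf M$? Is it equal to $\operatorname{Aut}F$, that is, is $\mathcal H_g(G)$ irreducible for every finite $p$-group $G$ with at most $g$ generators?*

The abelian theorem has been extended to Siegel varieties [Eke91, FC90], to the $p$-rank strata of the moduli of curves by Achter and Pries [AP08], and to more general Igusa varieties, see [vHX21]. All these results concern $p$-divisible groups. Non-abelian level structures go back to Deligne and Mumford [DM69], and were studied by Pikaart and de Jong [PJ95] when $|G|$ is invertible on the base. In characteristic zero and large genus, their components are classified by $H_2(G,\mathbb Z)$, see Dunfield and Thurston [DT06].

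The problem above is the characteristic $p$ case, for étale $p$-covers, of the classical problem of describing the components of Hurwitz spaces. We know of no printed formulation of this case, nor of an earlier determination of $\mathsf M$ beyond $F^{ab}$. Since $F$ is free, the invariant in $H_2(G,\mathbb Z)$ is not available, and one could expect irreducibility.

### The monodromy beyond abelian level

We measure $\mathsf M$ along the lower central series $\gamma_kF$. Let $H=F^{ab}\otimes\mathbb Q_p$ and let $L=\bigoplus L_k$ be the free Lie algebra on $H$. The elements of $\mathsf M$ that act trivially on $F/\gamma_{k+1}F$ span a subspace
$$\mathfrak m_k\subset \operatorname{Der}_k=\operatorname{Hom}(H,L_{k+1}).$$
There is a trace map $\operatorname{tr}\colon\operatorname{Der}_k\to C_k$ to the space of cyclic words of length $k$ in $H$. We write $C_k=C_k^+\oplus C_k^-$ for the eigenspace decomposition under $(-1)^k$ times the reversal of words. Section 2.2 gives the definitions.

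Our main result gathers Corollary 4.5 and Theorems 5.2 and 5.3.

**Theorem.** *Let $p$ be any prime and $g\geq2$.*

1. *One has $\operatorname{tr}(\mathfrak m_k)\subset C_k^+$ for all $k\geq2$. The image of $\mathsf M$ in $\operatorname{Aut}(F/\gamma_5F)$ has infinite index.*
2. *For $2\leq k\leq g-2$ one has $\mathfrak m_k=\operatorname{tr}^{-1}(C_k^+)$ and $\operatorname{Der}_k/\mathfrak m_k\simeq C_k^-$.*
3. *For the action on the maximal metabelian quotient of $F$, the corresponding cokernel is $\operatorname{Sym}^kH$ in every odd degree $k\geq3$, and zero in all other degrees.*

It follows, see Corollary 5.4, that for fixed $p$ and $g$ the number of components of $\mathcal H_g(G)$ is unbounded on $p$-groups of class $4$. The method also gives exact counts. For instance, let $p\geq5$ and $g\geq5$, and let $G$ be the free group of exponent $p$ and class $c$ on $g$ generators. Then $\mathcal H_g(G)$ is irreducible for $c\leq3$, and has exactly $p^{g(g+1)(g+2)/6}$ components for $c=4$. We do not determine $\mathfrak m_k$ for $k>g-2$.

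*The proof consists in enclosing $\mathsf M$ between two groups.* Section 2 constructs $\rho$ and recalls the Johnson homomorphisms. Section 3 establishes inclusions
$$\mathsf T\subset\mathsf M\subset\mathsf S.$$
The group $\mathsf T$ is generated by explicit automorphisms coming from stable curves, and $\mathsf S$ comes from the mapping class group in characteristic zero. Computing monodromy at the boundary is the approach of [Eke91] and, for Galois actions, of Ihara and Nakamura [IN97].

Section 4 proves the functional equation on $\mathsf S$. It is a variant of the unitarity of the Magnus representation, see Morita [Mor93], and of the resulting trace obstructions for mapping class groups [Mor93, ES14, Con15]. Section 5 shows that $\mathsf T$ realizes the traces that this equation allows. The kernel of the trace is supplied by a theorem of Satoh and Darné.

*Notations and conventions.* Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological. A basis of $F$ is denoted $x_1,\dots,x_g$, and $F^{disc}$ is the abstract free group on this basis. The $B_k$ are the Bernoulli numbers.

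## 2. The pro-$p$ monodromy of ordinary curves

We first construct the monodromy over the ordinary locus of the stable compactification, so that singular curves can serve as base points. We then introduce the graded Lie algebras by which it is measured, with coefficients in $\mathbb Q_p$ and in $\mathbb F_p$ at the same time.

### 2.1. Universal monodromy and Hurwitz stacks

**2.1.1.** Let $X$ be a connected proper nodal curve of arithmetic genus $g$ over an algebraically closed field of characteristic $p$. The Artin–Schreier sequence gives $H^2(X,\mathbb F_p)=0$. As $H^2(\pi_1^p(X),\mathbb F_p)$ injects into this group, $\pi_1^p(X)$ is free pro-$p$. The curve is *ordinary* if the rank is $g$. This holds exactly when the components of its normalization are ordinary.

Let $X\to S$ be a proper flat family of such ordinary curves over a locally noetherian base, with a section $x$. Let $G$ be a finite $p$-group. A *pointed $G$-torsor* is a $G$-torsor on $X$ with a trivialization along $x$. Pointed torsors have no non-trivial automorphisms, so they form an étale sheaf $\mathcal T_G$ on $S$.

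**Lemma 2.1.** *The sheaf $\mathcal T_G$ is locally constant and commutes with base change. Its stalk at a geometric point $s$ is $\operatorname{Hom}(\pi_1^p(X_s,x_s),G)$.*

*Proof.* The description of the stalks, and with it the compatibility with base change, is the proper base change theorem [SGA4, XII 5.1]. Every stalk thus has $|G|^g$ elements.

Choose a connected étale neighborhood $U$ of $s$ over which all elements of the stalk at $s$ are defined. Let $T,T'$ be two of them, and let $Y=\operatorname{Isom}_G(T,T')$. This is a finite étale cover of $X_U$, with a section over $x$. The Stein factorization of $Y\to U$ is finite étale over $U$ by [SGA1, X 1.2]. Hence the connected components of the fibers that meet the section form an open and closed subscheme $Y^0\subset Y$.

The pointed torsors $T,T'$ are isomorphic on a given fiber if and only if $Y^0\to X_U$ has degree one there. This degree is constant. So the chosen sections remain distinct in every stalk over $U$, and by counting they trivialize $\mathcal T_G$. ∎

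For $S$ connected, $\pi_1(S,s)$ acts on these stalks functorially in $G$. The action is therefore given by a homomorphism $\pi_1(S,s)\to\operatorname{Aut}\pi_1^p(X_s,x_s)$. For the universal curve, this defines $\rho$.

**2.1.2.** Let $\overline{\mathcal M}\subset\overline{\mathcal M}_{g,1}\otimes\overline{\mathbb F}_p$ be the open substack of ordinary stable curves. It is smooth and irreducible [DM69, Knu83], so $\pi_1(\mathcal M)\to\pi_1(\overline{\mathcal M})$ is onto. By Lemma 2.1, $\rho$ factors through $\pi_1(\overline{\mathcal M})$. We may thus compute $\mathsf M$ at any point of $\overline{\mathcal M}$, and transport it along paths.

**Lemma 2.2.** *The irreducible components of $\mathcal H_g(G)$ are in bijection with the orbits of $\mathsf M$ on $\operatorname{Epi}(F,G)$.*

*Proof.* Étale covers deform uniquely, so $\mathcal H_g(G)$ is étale over $\mathcal M_g\otimes\overline{\mathbb F}_p$. It is therefore smooth, and its ordinary locus is dense. Marking a point on the covering curve does not change the set of connected components of this locus, since that curve is connected. The resulting stack is the finite étale cover of $\mathcal M$ with fiber $\operatorname{Epi}(F,G)$. ∎

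### 2.2. Johnson homomorphisms and traces

**2.2.1.** From now on $\mathbb K$ denotes $\mathbb Q_p$ or $\mathbb F_p$. We fix an integer $n$, and only consider degrees $k<n$.

- If $\mathbb K=\mathbb Q_p$, then $n$ is arbitrary and $F_k=\gamma_kF$.
- If $\mathbb K=\mathbb F_p$, then $p$ is odd, $n=p-1$ and $F_k=\gamma_kF\cdot F^p$.

Let $\Lambda=\mathbb Z_p[[F]]$, with augmentation $\varepsilon$ and augmentation ideal $I$. Put $R=\mathbb K\otimes\Lambda/I^{n+1}$. The series $\exp$ and $\log$ and the Campbell–Hausdorff formula make sense in $R$.

Let $a_i=\log x_i$ and $H=\bigoplus\mathbb Ka_i$. Then $R$ is the tensor algebra $T(H)$ modulo degrees $>n$. For every $h\in F$, the element $\log h$ lies in the image of the free Lie algebra $L\subset T(H)$.

The inversion of $F$ extends to an anti-automorphism $*$ of $\Lambda$ and of $R$. It satisfies $y^*=-y$ for $y\in L$. Let $C_k$ be the quotient of $H^{\otimes k}$ by cyclic permutations, so that
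$$C:=IR/[R,R]=\bigoplus_{k=1}^nC_k.$$
We write $|u|$ for the class of $u$ in $C$, and $C_k^\pm$ for the eigenspaces of $*$.

Making the variables commute gives a map $\pi\colon C_k\to\operatorname{Sym}^kH$, and $*$ acts on $\operatorname{Sym}^kH$ by $(-1)^k$. The group $\operatorname{Aut}F$ acts on $C$. As it sends the $a_i$ to Lie elements, it acts on $\bigoplus\operatorname{Sym}^kH$ through $\mathrm{GL}(H)$. Each $\operatorname{Sym}^kH$ is irreducible under $\mathrm{GL}_g(\mathbb Z_p)$; for $\mathbb K=\mathbb F_p$ this uses $k<p$.

**2.2.2.** Let $\mathcal A_k=\operatorname{Ker}(\operatorname{Aut}F\to\operatorname{Aut}(F/F_{k+1}))$. The *Johnson homomorphism*
$$j_k\colon\mathcal A_k\longrightarrow\operatorname{Der}_k=\operatorname{Hom}(H,L_{k+1})$$
sends $\alpha$ to the map $a_i\mapsto\alpha(a_i)-a_i \bmod I^{k+2}$. We regard elements of $\operatorname{Der}_k$ as derivations of $T(H)$.

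The kernel of $j_k$ is $\mathcal A_{k+1}$, and its image spans $\operatorname{Der}_k$. The $j_k$ are equivariant for conjugation and send commutators to brackets, see [Dar19, §1].

For a subgroup $\mathsf G\subset\operatorname{Aut}F$, let $\mathfrak g_k$ be the $\mathbb K$-span of $j_k(\mathsf G\cap\mathcal A_k)$. Then $[\mathfrak g_k,\mathfrak g_l]\subset\mathfrak g_{k+l}$, and $\mathfrak g_k$ is stable under the image of $\mathsf G$ in $\mathrm{GL}(H)$. The spaces attached to $\mathsf T,\mathsf M,\mathsf S$ will be denoted $\mathfrak t_k,\mathfrak m_k,\mathfrak s_k$.

**2.2.3.** For $D\in\operatorname{Der}_k$, write $Da_i=\sum_j(J_D)_{ij}a_j$ with $(J_D)_{ij}\in H^{\otimes k}$. The *trace* of $D$ is
$$\operatorname{tr}D=\sum_i|(J_D)_{ii}|\in C_k.$$
It is a contraction, hence $\mathrm{GL}(H)$-equivariant.

**Lemma 2.3.**

1. *One has $\operatorname{tr}[D,E]=D(\operatorname{tr}E)-E(\operatorname{tr}D)$.*
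2. *The map $\pi\circ\operatorname{tr}\colon\operatorname{Der}_k\to\operatorname{Sym}^kH$ is onto. If $g>k$, then $\operatorname{tr}$ is onto, already over $\mathbb Z$.*

*Proof.* The Leibniz rule gives $J_{[D,E]}=D(J_E)-E(J_D)+J_EJ_D-J_DJ_E$, which implies (1).

Suppose $l\notin\{i_1,\dots,i_k\}$. The derivation that sends $a_l$ to $[a_{i_1},[\dots,[a_{i_k},a_l]\dots]]$ and kills the other generators has trace $|a_{i_1}\cdots a_{i_k}|$. For $g>k$ every cyclic word arises in this way. For every $g\geq2$ the word $a_1^k$ arises, and $\operatorname{Sym}^kH$ is irreducible. ∎

The trace was introduced as an obstruction to lifting automorphisms to $F^{disc}$ in [BGLM90], and in its commutative form in [Mor93]. We use the following result.

**Theorem 2.4** (Satoh [Sat12] over $\mathbb Q$, Darné [Dar19, §2] over $\mathbb Z$). *For $2\leq k\leq g-2$, the image of the $k$-th Johnson homomorphism of $\operatorname{Aut}F^{disc}$ is the kernel of the integral trace map.*

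The integral trace is onto a free abelian group by Lemma 2.3. So this image spans $\operatorname{Ker}(\operatorname{tr})\subset\operatorname{Der}_k$ for both choices of $\mathbb K$.

## 3. Degenerations and lifts of ordinary curves

This section contains the geometry of the proof. Three families of stable curves give a lower bound for $\mathsf M$, and a lift of the generic curve to characteristic zero gives an upper bound.

### 3.1. Rational curves and elliptic tails

**3.1.1.** A *rose* of genus $g$ is obtained from $\mathbb P^1$ with distinct points $x,P_1,Q_1,\dots,P_g,Q_g$ by gluing $P_i$ to $Q_i$ for each $i$. It defines a point of $\overline{\mathcal M}$.

A pointed $G$-torsor on a rose is canonically trivial on the normalization. It is thus given by gluing elements $(u_1,\dots,u_g)\in G^g$. This description is functorial in $G$, and defines a basis $x_1,\dots,x_g$ of the pro-$p$ fundamental group. We take a rose as base point and use this basis.

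**Definition 3.1.** Let $\mathsf T\subset\operatorname{Aut}F$ be generated by $\operatorname{Aut}F^{disc}$ and the automorphisms $x_i\mapsto x_i^{\lambda_i}$, for $(\lambda_i)\in(\mathbb Z_p^\times)^g$.

The group $\mathsf T$ maps onto $\mathrm{GL}_g(\mathbb Z_p)$. Moreover $\mathfrak t_1=\operatorname{Der}_1$, as one sees from the automorphisms $x_i\mapsto x_jx_ix_j^{-1}$ and $x_i\mapsto x_i[x_j,x_l]$ with $j,l\neq i$.

**3.1.2.** We now realize the generators of $\mathsf T$ by monodromy.

**Proposition 3.2.** *One has $\mathsf T\subset\mathsf M$.*

*Proof.* *Permutations and inversions.* Consider the family of roses over the connected space of ordered configurations $(x,P_1,\dots,Q_g)$. The gluing elements trivialize $\mathcal T_G$ over this space. A path from a configuration to a relabelling of it gives a loop in $\overline{\mathcal M}$. By permuting the pairs, or exchanging $P_i$ and $Q_i$, we obtain all permutations and inversions of the $x_i$.

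*Transvections.* Let $Z$ be a rose of genus $g-1$ with base point $x$ and a further smooth point $P$. The fiber of $\overline{\mathcal M}_{g-1,3}\to\overline{\mathcal M}_{g-1,2}$ over $(Z,x,P)$ is $Z$, by [Knu83]. It carries a stable family with sections $x,P,Q$. Contracting projective lines maps this family to $Z\times Z$ and sends $Q$ to the diagonal. Gluing $P$ to $Q$ gives a morphism $Z\to\overline{\mathcal M}$, whose general point is a rose with $(P_g,Q_g)=(P,z)$.

A pointed $G$-torsor on the fiber over $z\in Z$ consists of a pointed torsor $T$ on $Z$ and an isomorphism $T_P\simeq T_z$. The normalization of $Z$ trivializes $T_P$, so this isomorphism is simply a point of $T_z$. Therefore
$$\mathcal T_G|_Z=\bigsqcup_TT$$
as a cover of $Z$, where $T$ runs over the pointed torsors on $Z$.

A loop $w$ in $Z$ thus fixes $u_1,\dots,u_{g-1}$, and multiplies $u_g$ on one side by the monodromy of $T$ along $w$. In particular $\mathsf M$ contains an automorphism that multiplies $x_g$ by $x_1$ and fixes the other generators. By Nielsen's theorem, $\operatorname{Aut}F^{disc}\subset\mathsf M$.

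*Powers.* Move $z$ to $P$ along the normalization of $Z$. The fiber becomes $Z$ with a nodal cubic attached at $P$. The basis is transported to the basis $x_1,\dots,x_{g-1}$ of $\pi_1^p(Z)$, together with a generator $x_g$ of the pro-$p$ fundamental group of the cubic.

Now let the tail $E$ vary over the ordinary locus of $\overline{\mathcal M}_{1,1}\otimes\overline{\mathbb F}_p$. A pointed torsor on $Z\cup E$ is a pair of pointed torsors, on $Z$ and on $E$. So the monodromy of this family fixes $x_1,\dots,x_{g-1}$, and acts on $\pi_1^p(E)\simeq\mathbb Z_p$ by the Igusa character. This character is onto $\mathbb Z_p^\times$, see [Igu68] and [Kat73, Theorem 4.3]. Hence $\mathsf M$ contains $x_g\mapsto x_g^\lambda$ for every $\lambda\in\mathbb Z_p^\times$. ∎

### 3.2. From characteristic $p$ to the mapping class group

**3.2.1.** Let $\Pi^{disc}$ be the free group on $z_1,\dots,z_{2g}$, let $\Pi$ be its pro-$p$ completion, and put
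$$\omega=[z_1,z_2]\cdots[z_{2g-1},z_{2g}].$$
The stabilizer $\Gamma$ of $\omega$ in $\operatorname{Aut}\Pi^{disc}$ is the mapping class group of a genus $g$ surface with one boundary component. It maps onto that of the closed surface with one marked point [FM12].

Let $\overline\Gamma$ be the closure of $\Gamma$ in $\operatorname{Aut}\Pi$. In characteristic zero, the geometric fundamental group of $\mathcal M_{g,1}$ is the profinite completion of the mapping class group, with its usual action on the surface group [Oda97]. By compactness, its image in the automorphism group of $\Pi/\langle\!\langle\omega\rangle\!\rangle$ is the image of $\overline\Gamma$.

**3.2.2.** The specialization map transfers this information to $\mathsf M$.

**Proposition 3.3.** *There is a surjection $q\colon\Pi\to F$ with $q(\omega)=1$ such that $\mathsf M$ is contained in*
$$\mathsf S=\{\alpha\in\operatorname{Aut}F\mid \alpha\circ q=q\circ\varphi\ \text{ for some }\varphi\in\overline\Gamma\}.$$

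*Proof.* Let $W=W(\overline{\mathbb F}_p)$, with fraction field $K_0$. For $m>2g+2$, the stack $\mathcal M_{g,m}\otimes W$ is a smooth $W$-scheme with geometrically irreducible fibers. Let $\mathcal O$ be its local ring at the generic point of the special fiber. This is a discrete valuation ring with uniformizer $p$. Denote its fraction field by $K$ and its residue field by $\kappa$.

Let $(X,x)$ be the universal curve over $\mathcal O$ with its first section. The forgetful map to $\mathcal M_{g,1}$ is smooth and surjective with geometrically connected fibers. Hence $\operatorname{Gal}(\kappa^{sep}/\kappa)$ maps onto $\pi_1(\mathcal M)$, and we may take $F=\pi_1^p(X_{\kappa^{sep}},x)$.

Fix a strict henselization $\mathcal O^{sh}\subset\overline K$, with decomposition group $\Delta\subset\operatorname{Gal}(\overline K/K)$. Pointed torsors on $X_{\kappa^{sep}}$ lift uniquely to $X_{\mathcal O^{sh}}$, and then restrict to $X_{\overline K}$. This gives the specialization map
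$$\Pi/\langle\!\langle\omega\rangle\!\rangle\simeq\pi_1^p(X_{\overline K},x)\longrightarrow F.$$
It is $\Delta$-equivariant by construction, and onto by [SGA1, X 2.4]. It defines $q$.

Every finite extension of $K_0$ is given by an Eisenstein polynomial, which remains Eisenstein over $\mathcal O^{sh}$. So the inertia subgroup of $\Delta$ maps onto $\operatorname{Gal}(\overline K_0/K_0)$. Every element of $\operatorname{Gal}(\kappa^{sep}/\kappa)$ therefore lifts to an element of $\Delta$ that fixes $\overline K_0$. Such a lift acts on $\pi_1^p(X_{\overline K},x)$ through $\pi_1(\mathcal M_{g,1}\otimes\overline K_0)$, hence through $\overline\Gamma$. ∎

**Remark 3.4.** The group $\mathsf S$ is a pro-$p$ analogue of the weight zero part of Hain's relative weight filtration attached to a handlebody. Hain shows in [Hai08] that this part is larger than the closure of $\operatorname{Aut}F^{disc}$. Proposition 5.1 exhibits the same phenomenon inside $\mathsf M$.

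## 4. A functional equation by Fox calculus

We attach a logarithmic Whitehead torsion to each automorphism of $F$, and prove that it is self-dual on $\mathsf S$. The duality comes from the invariance of the word $\omega$.

### 4.1. The torsion cocycle

**4.1.1.** We use Fox calculus for free pro-$p$ groups as in [Iha86]. The ideal $I$ is free as a left $\Lambda$-module on the $x_j-1$. Applying $*$, it is free as a right module on the $x_j^{-1}-1$. The Fox derivatives of $w\in F$ are defined by
$$w-1=\sum_j\frac{\partial w}{\partial x_j}(x_j-1).$$
The Jacobian matrix $J(\alpha)=(\partial\alpha(x_i)/\partial x_j)_{i,j}$ depends continuously on $\alpha\in\operatorname{Aut}F$. It satisfies the chain rule $J(\alpha\beta)=\alpha(J(\beta))J(\alpha)$. The same holds for $\Pi$.

For $N\in\mathrm{GL}_r(\Lambda)$, let
$$t(N)=\big|\operatorname{Trace}\log(\varepsilon(N)^{-1}N)\big|\in C.$$
The class in $C$ of the trace of a commutator of matrices is zero. By the Campbell–Hausdorff formula, $t$ is thus a homomorphism.

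The map $t$ is continuous and $\operatorname{Aut}F$-equivariant. On a block triangular matrix it is the sum of its values on the diagonal blocks. Finally $t(N^\dagger)=t(N)^*$, where $(N^\dagger)_{ij}=(N_{ji})^*$.

**Definition 4.1.** The *torsion* of $\alpha\in\operatorname{Aut}F$ is $\tau(\alpha)=t(J(\alpha))\in C$.

**4.1.2.** The torsion is a cocycle whose leading term is the trace.

**Lemma 4.2.** *One has $\tau(\alpha\beta)=\tau(\alpha)+\alpha\tau(\beta)$. For $\alpha\in\mathcal A_k$, one has $\tau(\alpha)\equiv\operatorname{tr}j_k(\alpha)$ modulo degrees $>k$.*

*Proof.* The first formula follows from the chain rule. For the second, put $D=j_k(\alpha)$. Then $\alpha(x_i)-x_i\equiv Da_i$ modulo $I^{k+2}R$, so $J(\alpha)\equiv1+J_D$ modulo $I^{k+1}R$. ∎

### 4.2. Duality

**4.2.1.** Choose a homomorphic section $\sigma$ of $q$, and put $\tilde x_i=\sigma(x_i)$. Complete the $\tilde x_i$ to a basis of $\Pi$ by elements $y_1,\dots,y_g$. After replacing $y_i$ by $y_i\,\sigma q(y_i)^{-1}$, we may assume that $q(y_i)=1$.

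Applying $q$ to the definition of the Fox derivatives in this basis gives
$$q\Big(\frac{\partial w}{\partial\tilde x_j}\Big)=\frac{\partial q(w)}{\partial x_j}\qquad(w\in\Pi).\tag{4.2.1}$$
Let $\varphi\in\overline\Gamma$ and $\alpha\in\operatorname{Aut}F$ satisfy $q\varphi=\alpha q$. Write $J(\varphi)$ for the Jacobian matrix in the basis $(\tilde x,y)$. By (4.2.1),
$$q(J(\varphi))=\begin{pmatrix}A&*\\0&A'\end{pmatrix},\qquad A=J(\alpha),\qquad A'_{ij}=q\Big(\frac{\partial\varphi(y_i)}{\partial y_j}\Big).$$

**Proposition 4.3.** *There is a matrix $P\in\mathrm{GL}_g(\Lambda)$, independent of $\varphi$, such that $A^\dagger\,\alpha(P)\,A'=P$.*

*Proof.* Put $v_i=q(\partial\omega/\partial y_i)$. Since $\omega$ is a product of commutators, $v_i$ lies in $I$. We define $P$ by
$$v_i=\sum_l(x_l^{-1}-1)P_{li}.$$

Modulo the cube of the augmentation ideal, write $\omega-1\equiv\sum c_{z,z'}(z-1)(z'-1)$, where $z,z'$ run over the basis $(\tilde x,y)$. The matrix $(c_{z,z'})$ represents the standard symplectic tensor, so it is invertible over $\mathbb Z_p$. Its $(\tilde x,\tilde x)$-block vanishes because $q(\omega)=1$. Hence its $(\tilde x,y)$-block is invertible. This block is $-\varepsilon(P)$. As $\Lambda$ is local, $P$ is invertible.

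Now differentiate $\varphi(\omega)=\omega$ with respect to $y_j$ and apply $q$. By (4.2.1) we have $q(\partial\omega/\partial\tilde x_i)=0$, so the chain rule gives
$$v_j=\sum_i\alpha(v_i)A'_{ij}.$$
Applying $*$ to $\alpha(x_l)-1=\sum_mA_{lm}(x_m-1)$ gives $\alpha(x_l^{-1})-1=\sum_m(x_m^{-1}-1)A_{lm}^*$. Therefore
$$\sum_m(x_m^{-1}-1)P_{mj}=\sum_m(x_m^{-1}-1)\big(A^\dagger\alpha(P)A'\big)_{mj}.$$
The $x_m^{-1}-1$ form a basis of the right module $I$, which proves the formula. ∎

**4.2.2.** We combine this duality with the vanishing of the torsion on $\overline\Gamma$.

**Theorem 4.4.** *There is an element $c\in C$ such that, for all $\alpha\in\mathsf S$,*
$$\tau(\alpha)-\tau(\alpha)^*\equiv\alpha(c)-c\pmod{C_1}.$$

*Proof.* Let $J_0(\varphi)$ be the Jacobian matrix in the basis $z_1,\dots,z_{2g}$. For $\varphi\in\operatorname{Aut}\Pi^{disc}$, Nielsen's theorem and the chain rule express $J_0(\varphi)$ as a product of elementary matrices and of monomial matrices with entries in $\pm\Pi^{disc}$. The map $t$ vanishes on elementary matrices. For $h\in F$ we have $|\log h|\in C_1$, because $\log h$ is a Lie element. Hence $t(qJ_0(\varphi))\in C_1$. By continuity, this holds for all $\varphi\in\overline\Gamma$.

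Let $U$ be the invertible matrix of Fox derivatives of the basis $(\tilde x,y)$ with respect to the $z_i$. Then $J(\varphi)U=\varphi(U)J_0(\varphi)$. For $q\varphi=\alpha q$, applying $t\circ q$ gives
$$\tau(\alpha)+t(A')\equiv\alpha(t(qU))-t(qU)\pmod{C_1}.$$
Applying $t$ to Proposition 4.3 gives
$$\tau(\alpha)^*+t(A')=t(P)-\alpha(t(P)).$$
Subtracting, we obtain the theorem with $c=t(qU)+t(P)$. ∎

**Corollary 4.5.** *For $k\geq2$ one has $\operatorname{tr}(\mathfrak m_k)\subset\operatorname{tr}(\mathfrak s_k)\subset C_k^+$. For odd $k\geq3$, the quotient $\operatorname{Der}_k/\mathfrak m_k$ maps onto $\operatorname{Sym}^kH$. The image of $\mathsf M$ in $\operatorname{Aut}(F/\gamma_5F)$ has infinite index.*

*Proof.* For $\alpha\in\mathcal A_k$, the element $\alpha(c)-c$ lies in degrees $>k$. The first assertion is thus the degree $k$ part of Theorem 4.4, by Lemma 4.2 and Proposition 3.3.

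For odd $k$ we have $\pi(C_k^+)=0$, and Lemma 2.3 gives the second assertion. Taking $\mathbb K=\mathbb Q_p$ and $k=3$, we see that $j_3(\mathsf M\cap\mathcal A_3)$ has infinite index in $j_3(\mathcal A_3)\simeq\mathcal A_3/\mathcal A_4$. ∎

## 5. The non-abelian Igusa problem

It remains to show that the functional equation is sharp. We first produce the commutative traces of even degree, which settles the metabelian quotient. We then obtain all self-dual cyclic words by taking brackets with Nielsen automorphisms.

### 5.1. The case of the metabelian quotient

**Proposition 5.1.** *Let $k\geq2$ be even. If $\mathbb K=\mathbb F_p$, assume that $p$ does not divide the numerator of $B_k$. Then $\pi(\operatorname{tr}\mathfrak t_k)=\operatorname{Sym}^kH$.*

*Proof.* Let $\bar\tau\colon\mathsf T\to\operatorname{Sym}^kH$ be the degree $k$ part of $\pi\circ\tau$. It is a cocycle for the linear action of $\mathsf T$.

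Choose an integer $\lambda>1$ that generates $\mathbb F_p^\times$. Then $1,\lambda,\dots,\lambda^k$ are distinct in $\mathbb K$. Let $s\in\mathsf T$ be given by $s(x_i)=x_i^\lambda$ for all $i$. Its Jacobian matrix is diagonal, with entries $(x_i^\lambda-1)/(x_i-1)$.

The coefficient of $a^k$ in $\log((e^a-1)/a)$ is $b=B_k/(k\cdot k!)$, which is non-zero in $\mathbb K$. Hence
$$\bar\tau(s)=(\lambda^k-1)f,\qquad f=b\,(a_1^k+\dots+a_g^k).$$
The cocycle $\theta(\alpha)=\bar\tau(\alpha)-(\alpha f-f)$ therefore vanishes at $s$.

Let $\nu$ send $x_1$ to $x_1x_2$ and fix the other generators. Its Jacobian matrix is elementary, so $\bar\tau(\nu)=0$, and
$$\theta(\nu)=-b\big((a_1+a_2)^k-a_1^k\big)\neq0.$$
We have $\theta(s\nu)=\lambda^k\theta(\nu)$ and $\theta(\nu s)=\theta(\nu)$, and these two values differ. But $s\nu$ and $\nu s$ have the same linear part. So $\theta$ does not vanish on $\mathsf T\cap\mathcal A_1$.

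On $\mathsf T\cap\mathcal A_1$, the map $\theta$ is a homomorphism and equals $\bar\tau$. It vanishes on $\mathsf T\cap\mathcal A_{k+1}$. Let $m\leq k$ be the largest integer such that $\theta(\alpha)\neq0$ for some $\alpha\in\mathsf T\cap\mathcal A_m$.

Since $j_m(s\alpha s^{-1})=\lambda^mj_m(\alpha)$, the elements $s\alpha s^{-1}$ and $\alpha^{\lambda^m}$ agree modulo $\mathsf T\cap\mathcal A_{m+1}$. Thus
$$\lambda^k\theta(\alpha)=\theta(s\alpha s^{-1})=\lambda^m\theta(\alpha),$$
and $m=k$. By Lemma 4.2 we get $\pi(\operatorname{tr}\mathfrak t_k)\neq0$. We conclude by the irreducibility of $\operatorname{Sym}^kH$. ∎

For the rest of this subsection, $\mathbb K=\mathbb Q_p$. Let $\Phi=F/F''$ be the free metabelian pro-$p$ group. Its rational graded Lie algebra is $L/L''$. The construction of 2.2.2, applied to the image of $\mathsf M$ in $\operatorname{Aut}\Phi$, gives subspaces
$$\mathfrak m_k^{met}\subset\operatorname{Der}_k^{met}=\operatorname{Hom}(H,(L/L'')_{k+1}).$$
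After abelianization, Fox derivatives vanish on $F''$, and their graded counterparts vanish on $L''$. So $\pi\circ\operatorname{tr}$ factors through a surjection $\overline{\operatorname{tr}}\colon\operatorname{Der}_k^{met}\to\operatorname{Sym}^kH$.

**Theorem 5.2.** *For all $p$ and all $g\geq2$, one has $\mathfrak m_k^{met}=\operatorname{Ker}\overline{\operatorname{tr}}$ if $k\geq3$ is odd, and $\mathfrak m_k^{met}=\operatorname{Der}_k^{met}$ otherwise.*

*Proof.* The case $k=1$ was noted after Definition 3.1. Let $k\geq2$, and write $V(\mu)$ for the irreducible representation of $\mathrm{GL}(H)$ of highest weight $\mu$. Then $(L/L'')_{k+1}=V(k,1)$, and Pieri's rule gives
$$\operatorname{Der}_k^{met}=\operatorname{Sym}^kH\oplus V(k-1,1)\oplus V(k,1,0,\dots,0,-1).$$
The last summand is absent for $g=2$. The summands other than the first one form $\operatorname{Ker}\overline{\operatorname{tr}}$.

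The space $\mathfrak m_k^{met}$ is a subrepresentation, and it contains the image of $\mathfrak t_k$. The inner automorphisms by elements of $\gamma_kF$ give $V(k-1,1)$. For $g\geq3$, consider the automorphism
$$x_g\mapsto x_g\,[x_1,[\dots,[x_1,x_2]\dots]]$$
with $k$ occurrences of $x_1$. It gives a non-zero vector of weight $(k,1,0,\dots,0,-1)$, hence the last summand. For even $k$, the first summand is provided by Proposition 5.1.

Let $k$ be odd, and let $\alpha\in\mathsf M$ act trivially on $\Phi/\gamma_{k+1}\Phi$, with image $D\in\operatorname{Der}_k^{met}$. Write $\alpha(x_i)=w_iu_ix_i$ with $w_i\in F''$ and $u_i\in\gamma_{k+1}F$. The automorphism $x_i\mapsto u_ix_i$ lies in $\mathcal A_k$. It has the same action on $\Phi$ and the same abelianized Jacobian matrix as $\alpha$. So the degree $k$ part of $\pi\tau(\alpha)$ is $\overline{\operatorname{tr}}D$.

As $\alpha$ acts trivially on $\operatorname{Sym}H$, Theorem 4.4 gives $2\,\overline{\operatorname{tr}}D=0$. ∎

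For the discrete free metabelian group, the corresponding cokernel is $\operatorname{Sym}^kH$ in every degree $k\geq2$, see Satoh [Sat09] for $g\geq4$. The difference in even degrees is the contribution of the elliptic tails.

### 5.2. General conclusion

**Theorem 5.3.** *Let $2\leq k\leq g-2$. If $\mathbb K=\mathbb F_p$, assume that $k\leq p-2$ and that $p$ divides none of the numerators of the $B_l$ with $l$ even and $2\leq l\leq k$. Then*
$$\mathfrak t_k=\mathfrak m_k=\mathfrak s_k=\operatorname{tr}^{-1}(C_k^+),\qquad\operatorname{Der}_k/\mathfrak m_k\simeq C_k^-.$$

*Proof.* By Theorem 2.4, Propositions 3.2 and 3.3, and Corollary 4.5, we have
$$\operatorname{Ker}(\operatorname{tr})\subset\mathfrak t_k\subset\mathfrak m_k\subset\mathfrak s_k\subset\operatorname{tr}^{-1}(C_k^+).$$
The trace is onto by Lemma 2.3. It thus suffices to prove that $\operatorname{tr}\mathfrak t_k=C_k^+$, which we do by induction on $k$.

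By the Poincaré–Birkhoff–Witt theorem, $H^{\otimes k}$ is spanned by the symmetrized products
$$\xi_1\odot\dots\odot\xi_m=\sum_{\varsigma\in\mathfrak S_m}\xi_{\varsigma(1)}\cdots\xi_{\varsigma(m)},$$
where the $\xi_i$ are Lie monomials in $a_1,\dots,a_g$ of total degree $k$. Here we use that $k!$ is invertible in $\mathbb K$. The involution $*$ acts on such a product by $(-1)^m$. Hence $C_k^+$ is spanned by the classes with $m$ even.

Suppose that $m$ is even and $m<k$. We may assume that $\xi_1$ has degree $d\geq2$. Since $g>k$, some generator $a_l$ occurs in none of the $\xi_i$. Let $D$ send $a_l$ to $\xi_1$ and kill the other generators. Then $\operatorname{tr}D=0$. Moreover $D\in\mathfrak t_{d-1}$: it is the Johnson image of $x_l\mapsto x_lw$, where $w$ is the group commutator corresponding to $\xi_1$.

The class $u=|a_l\odot\xi_2\odot\dots\odot\xi_m|$ lies in $C^+_{k-d+1}$, and $2\leq k-d+1<k$. By induction, $u=\operatorname{tr}E$ for some $E\in\mathfrak t_{k-d+1}$. Lemma 2.3 gives
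$$\operatorname{tr}[D,E]=D(u)=|\xi_1\odot\dots\odot\xi_m|.$$
So $\operatorname{tr}\mathfrak t_k$ contains all classes with $m$ even and $m<k$. For odd $k$, this finishes the proof.

For even $k$, the classes with $m=k$ span a subspace that $\pi$ maps isomorphically onto $\operatorname{Sym}^kH$. The other classes are killed by $\pi$. Thus $\operatorname{tr}\mathfrak t_k$ contains the kernel of $\pi$ on $C_k^+$. It maps onto $\operatorname{Sym}^kH$ by Proposition 5.1, so it equals $C_k^+$. This also covers the initial case $k=2$, where the kernel is zero. ∎

Counting necklaces, and those fixed by reversal, gives
$$d_k(g):=\dim C_k^-=\frac1{2k}\sum_{e\mid k}\phi(e)g^{k/e}+\begin{cases}\ \ \tfrac12\,g^{(k+1)/2}&k\text{ odd},\\[2pt]-\tfrac14(g+1)g^{k/2}&k\text{ even},\end{cases}$$
where $\phi$ is Euler's function. In particular $d_2(g)=0$ and $d_3(g)=g(g+1)(g+2)/6$.

We finally translate these results to Hurwitz stacks. Let $G_{g,c}=F/(\gamma_{c+1}F\cdot F^p)$ be the free group of exponent $p$ and class $c$ on $g$ generators.

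**Corollary 5.4.** *Let $g\geq2$.*

1. *If the finite $p$-group $G$ is generated by fewer than $g$ elements, then $\mathcal H_g(G)$ is irreducible.*
2. *For every $p$, the number of components of $\mathcal H_g(G)$ is unbounded as $G$ runs over the finite $p$-groups of class at most $4$.*
3. *For $p\geq5$, the stack $\mathcal H_g(G_{g,4})$ has at least $p^{g(g+1)(g+2)/6}$ components.*
4. *Let $2\leq c<\min(p,g)$, and suppose that $p$ divides none of the numerators of the $B_l$ with $l$ even and $2\leq l<c$. Then $\mathcal H_g(G_{g,c})$ has exactly $p^{\,d_2(g)+\dots+d_{c-1}(g)}$ components.*

*Proof.* We apply Lemma 2.2 throughout. Dunwoody's theorem [Dun70] states that $\operatorname{Aut}F^{disc}$ is transitive on the generating $g$-tuples of a finite solvable group generated by fewer than $g$ elements. With Proposition 3.2, this gives (1).

Suppose that $G$ is a finite quotient of $F$ by a verbal subgroup contained in the Frattini subgroup. Every surjection $F\to G$ then has the same kernel, and $\operatorname{Aut}F\to\operatorname{Aut}G$ is onto. So the number of components is the index of the image of $\mathsf M$ in $\operatorname{Aut}G$.

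For $G=F/(\gamma_5F\cdot F^{p^m})$, the groups $\operatorname{Aut}G$ have inverse limit $\operatorname{Aut}(F/\gamma_5F)$. The index is thus unbounded in $m$ by Corollary 4.5, which proves (2).

For $G=G_{g,c}$ with $c<p$, take $\mathbb K=\mathbb F_p$. Since $\mathsf M$ maps onto $\mathrm{GL}_g(\mathbb F_p)$, the index is
$$\prod_{k=1}^{c-1}[\operatorname{Der}_k:\mathfrak m_k].$$
The factor for $k=1$ is trivial. Now (3) follows from Corollary 4.5 with $k=3$, and (4) from Theorem 5.3. ∎

**Remark 5.5.**

(i) The Bernoulli condition in (4) is automatic for $c\leq12$, since the numerators of $B_2,\dots,B_{10}$ are $\pm1$ or $5$. It is used only in Proposition 5.1, and we do not know whether it is necessary.

(ii) In genus two, the hyperelliptic involution centralizes the outer monodromy and acts by $-1$ on $F^{ab}$. This already forces restrictions in odd degrees. For $g\geq3$ the generic curve has no non-trivial automorphism, and the components in Corollary 5.4 are separated by the torsion.
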